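\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thma}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}

\numberwithin{equation}{section}

\begin{document}

\title[Ergodicity of $C^2$ Anosov metrics]{Anosov metrics of class $C^2$, averaged curvature and ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of a $C^2$ Riemannian metric on a closed manifold is ergodic, and even has the Kolmogorov property, as soon as it is Anosov. In particular this holds for every $C^2$ metric of negative curvature. Such flows are only of class $C^1$, and no modulus of continuity is imposed on the curvature. As a consequence, in the space of all $C^2$ metrics on a closed surface the stably ergodic metrics are precisely the Anosov ones.
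\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected smooth manifold of dimension $n\ge 2$ and let $g$ be a Riemannian metric of class $C^2$ on $M$. The curvature tensor of $g$ is then continuous, and the geodesic flow $\phi^t$ on the unit tangent bundle $SM$ is of class $C^1$ and preserves the Liouville measure $m$. We call $g$ an Anosov metric if there are constants $a,C>0$ and a continuous invariant splitting
$$
TSM=E^s\oplus E^u\oplus E^0,
$$
with $E^0$ tangent to the orbits, such that
$$
\|D\phi^t|_{E^s}\|\le Ce^{-at}\quad\text{and}\quad \|D\phi^{-t}|_{E^u}\|\le Ce^{-at}
$$
for all $t\ge0$. Metrics of negative curvature are Anosov, and the Anosov metrics form a $C^2$ open set.

For sufficiently smooth metrics of negative curvature, ergodicity was proved by Hopf \cite{Ho39} on surfaces and by Anosov \cite{An67} in all dimensions. Anosov's theorem covers all sufficiently smooth Anosov metrics and gives the Kolmogorov property, see also \cite{AS67}. The proof rests on the absolute continuity of the stable and unstable foliations. This is derived from a H\"older, or at least Dini, modulus of continuity of $D\phi^t$, which the curvature of a $C^2$ metric need not provide. The account in \cite{Br95}, for instance, assumes that $g$ is $C^3$. For general systems the modulus cannot simply be dropped. Robinson and Young \cite{RY80} found a $C^1$ Anosov diffeomorphism whose foliations are not absolutely continuous, and Quas \cite{Qu96} found a non-ergodic $C^1$ expanding map preserving Lebesgue measure. Whether volume preserving Anosov systems of class $C^1$ are ergodic is an old question (see e.g.\ \cite{BPSW01}). Our main result answers it for Riemannian geodesic flows. We know of no earlier answer, even for surfaces of negative curvature.

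\begin{thma}\label{thm:ergodic}
Let $g$ be an Anosov metric of class $C^2$ on a closed connected manifold. Then the time one map of its geodesic flow is a Kolmogorov automorphism with respect to the normalized Liouville measure. In particular, the geodesic flow is ergodic and mixing.
\end{thma}

\begin{conjecture}
We expect that a bound on the curvature can replace its uniform continuity. For example, the geodesic flow of every complete manifold of finite volume and pinched negative curvature should be ergodic, with no assumption on the derivatives of the curvature. This is not proved here.
\end{conjecture}

Knieper and Schulz \cite{KS22}, building on Contreras and Mazzucchelli \cite{CM21}, showed that a smooth metric on a closed surface is Anosov if and only if all $C^2$ close smooth metrics have ergodic geodesic flows. Theorem \ref{thm:ergodic} shows, in every dimension, that ergodicity of an Anosov metric survives all $C^2$ small perturbations, smooth or not. For surfaces this leads to the following characterization.

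\begin{thma}\label{thm:stable}
Let $M$ be a closed connected surface and let $\mathcal R^2(M)$ be the space of all Riemannian metrics of class $C^2$ on $M$, with the $C^2$ topology. A metric lies in the interior of the set of metrics in $\mathcal R^2(M)$ with ergodic geodesic flow if and only if it is Anosov. The statement remains true with ``topologically transitive'' in place of ``ergodic''.
\end{thma}

An auxiliary step, similar to one in \cite{KS22}, is to study a metric through the Anosov metrics converging to it, and to carry to the $C^2$ limit the absence of conjugate points. It is used twice. In Section \ref{sec:jacobi} it provides global polar coordinates, in which the Liouville measure has an explicit density. In Section \ref{sec:ergodic} it is combined, as in \cite{KS22}, with Ruggiero's perturbation \cite{Ru91} to prove Theorem \ref{thm:stable}. The new point is that the curvature tensor lives on $M$ and not on $SM$, so that its fast oscillations cancel along most geodesics. This is an elementary case of the velocity averaging of kinetic theory \cite{GLPS88}, or of the smoothing property of the geodesic X-ray transform (see e.g.\ \cite{SU04}). It implies that the unstable Jacobian is H\"older continuous in the mean (Section \ref{sec:average}), and this suffices for the absolute continuity that Hopf's argument needs (Section \ref{sec:broken}).

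\section{Jacobi fields of Anosov metrics of class $C^2$}\label{sec:jacobi}
Let $\pi:SM\to M$ be the projection and $\gamma_v$ the geodesic with initial vector $v$. We write $dx$ for the Riemannian volume and $dv$ for the standard measure on $S_xM$, so that $dm=dx\,dv$. Distances in $SM$ refer to the Sasaki metric. The letter $C$ denotes constants which depend only on $g$ and on auxiliary choices fixed once and for all.

A vector in $T_vSM$ is identified with the initial value $(J(0),J'(0))$ of a Jacobi field along $\gamma_v$, and $D\phi^t$ maps it to $(J(t),J'(t))$. In a parallel orthonormal frame of the normal bundle of $\gamma_v$, the Jacobi equation reads
$$
J''+R(t)J=0,
$$
where the matrix $R(t)$ is symmetric, continuous and uniformly bounded. Let $A_v(t)$ be the matrix solution with $A_v(0)=0$ and $A_v'(0)=\id$. The exponential map is of class $C^1$, and in polar coordinates $y=\gamma_v(t)$ the volume element is $dy=|\det A_v(t)|\,dt\,dv$.

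We identify the unit tangent bundles of different metrics by radial projection. Then $C^2$ convergence of metrics implies $C^1$ convergence of the generators of their geodesic flows. We use the basic theory of Anosov flows of class $C^1$: openness, continuous dependence of the splitting on the generator, and local product structure (see \cite{FH19}). We also need the following result of Klingenberg \cite{Kl74} and Eberlein \cite{Eb73}. A recent account of Klingenberg's theorem is \cite{AM26}.

\begin{theorem}\label{thm:KE}
A smooth Anosov metric on a closed manifold has no conjugate points. If its sectional curvature is at least $-b^2$, then for each $v\in SM$
$$
E^u(v)=\{(\xi,U(v)\xi)\mid \xi\in v^\perp\},
$$
where $U(v)$ is a symmetric endomorphism of $v^\perp$ with $\|U(v)\|\le b$.
\end{theorem}

The bound on $U$ involves only two derivatives of the metric and therefore survives $C^2$ limits.

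\begin{proposition}\label{prop:limit}
Let $g$ be an Anosov metric of class $C^2$. Then $E^u$ is the graph of a continuous field $U$ of symmetric endomorphisms, and $g$ has no conjugate points.
\end{proposition}
\begin{proof}
Choose smooth metrics $g_j$ converging to $g$ in the $C^2$ topology. For large $j$ they are Anosov and have a common lower curvature bound $-b^2$. Their unstable, horizontal and vertical bundles converge to those of $g$. A limit of graphs of symmetric endomorphisms of norm at most $b$ is again such a graph. This gives $U$, which is continuous because $E^u$ is.

Fix $v$ and let $Y(t)$ solve $Y'=U(\phi^tv)Y$, $Y(0)=\id$, in a parallel frame. Since $E^u$ is invariant, $Y$ solves the Jacobi equation. Since $U$ is bounded, the Anosov property gives
\begin{equation}\label{eq:Y}
\|Y(s)Y(t)^{-1}\|\le Ce^{-a(t-s)}\qquad\text{for } s\le t.
\end{equation}
Differentiating twice and using the symmetry of $U$, one checks that
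\begin{equation}\label{eq:A}
A_v(t)=Y(t)B(t),\qquad\text{where}\quad B(t)=\int_0^t Y(s)^{-1}\bigl(Y(s)^{-1}\bigr)^*\,ds .
\end{equation}
The matrix $B(t)$ is positive definite for $t>0$. Hence $A_v(t)$ is invertible.
\end{proof}

Let $g$ be an Anosov metric of class $C^2$, let $X$ be the universal cover of $M$ and let $\Gamma$ be the group of deck transformations. By the Cartan--Hadamard argument each map $\exp_x:T_xX\to X$ is a $C^1$ diffeomorphism. So two points of $X$ are joined by a unique geodesic. It is minimizing and depends in a $C^1$ way on its end points. Functions on $SM$ are lifted to $SX$ without change of notation.

\begin{definition}
The unstable Jacobian is the continuous function $\psi(v)=\tr U(v)$ on $SM$. For $v\in S_xX$, $\ell>0$ and $y=\gamma_v(\ell)$ we put $\Theta(x,y)=\det A_v(\ell)$.
\end{definition}

\begin{proposition}\label{prop:theta}
Let $v\in S_xX$ and $y=\gamma_v(\ell)$.
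\begin{enumerate}
\item We have $\Theta(x,y)=\Theta(y,x)$. If $\ell\ge1$, then
$$
\Bigl|\log\Theta(x,y)-\int_0^\ell\psi(\phi^tv)\,dt\Bigr|\le C.
$$
\item Let $\ell\ge2$ and $d(x,\tilde x),\,d(y,\tilde y)\le\varepsilon\le\frac12$. If $\tilde v\in S_{\tilde x}X$ points to $\tilde y$, then $d(\phi^tv,\phi^t\tilde v)\le C\varepsilon$ for $0\le t\le\ell+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\hat A$ be the matrix Jacobi field with $\hat A(\ell)=0$ and $\hat A'(\ell)=-\id$. The Wronskian $\hat A^*A_v'-(\hat A')^*A_v$ is constant, so $\hat A(0)^*=A_v(\ell)$. This is the symmetry of $\Theta$. By \eqref{eq:Y} and the bound on $U$ we have $C^{-1}\id\le B(\ell)\le C\,\id$ for $\ell\ge1$. Since $\log\det Y(\ell)=\int_0^\ell\psi(\phi^tv)\,dt$, assertion (1) follows from \eqref{eq:A}.

For $\ell\ge1$ and $0\le t\le\ell$ we have
$$
A_v(t)A_v(\ell)^{-1}=Y(t)Y(\ell)^{-1}-\Bigl(\int_t^\ell Y(t)Y(s)^{-1}\bigl(Y(s)^{-1}\bigr)^*ds\Bigr)B(\ell)^{-1}Y(\ell)^{-1},
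$$
and this is uniformly bounded by \eqref{eq:Y}. The same holds for the reversed geodesic. Every normal Jacobi field $J$ is the sum of one vanishing at $0$ and one vanishing at $\ell$. Hence $|J(t)|\le C(|J(0)|+|J(\ell)|)$ on $[0,\ell]$. As $R$ is bounded, we get
\begin{equation}\label{eq:bvp}
|J(t)|+|J'(t)|\le C\bigl(|J(0)|+|J(\ell)|\bigr)\qquad\text{for } 0\le t\le\ell+2 .
\end{equation}
To prove (2), move $x$ to $\tilde x$ and $y$ to $\tilde y$ along geodesics parametrized on $[0,1]$, and join corresponding points by unit speed geodesics. Their lengths lie in $[\ell-1,\ell+1]$. The variation fields are Jacobi fields. Their tangential parts are constant and at most $\varepsilon$, and their normal parts are at most $\varepsilon$ at both end points. Integrating \eqref{eq:bvp} over the variation gives (2).
\end{proof}

\section{Averages along geodesics and the unstable Jacobian}\label{sec:average}
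For a bounded function $h$ on $M$ and $\tau>0$ we put
$$
I_\tau h(v)=\frac1\tau\int_0^\tau h(\gamma_v(t))\,dt .
$$
If $f$ has compact support in a coordinate chart, $f_\delta$ denotes its convolution in this chart with a fixed even mollifier, rescaled to have support in the ball of radius $\delta$. The difference $f-f_\delta$ may tend to zero arbitrarily slowly. Its averages along geodesics do not.

\begin{proposition}\label{prop:average}
Let $g$ be a metric of class $C^2$ and let $f$ be a continuous function with compact support in a coordinate chart. For small $\tau>0$ and $\delta=\tau^{n+2}$ we have
$$
\int_{SM}|I_\tau(f-f_\delta)|^2\,dm\le C\tau\,\|f\|_\infty^2 ,
$$
where $C$ depends only on $g$, the chart and the support of $f$.
\end{proposition}
\begin{proof}
Assume $\|f\|_\infty=1$ and put $h=f-f_\delta$, so that $|h|\le2$. Expanding the square and using the invariance of $m$, we find
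$$
\int_{SM}|I_\tau h|^2\,dm=2\int_M h(x)H(x)\,dx,\qquad
H(x)=\int_{S_xM}\int_0^\tau\frac{\tau-t}{\tau^2}\,h(\gamma_v(t))\,dt\,dv .
$$
It suffices to show that $|H(x)|\le C\tau$. Let $\tau$ be smaller than the injectivity radius and define
$$
K_x(y)=\frac{\max\{\tau-d(x,y),0\}}{\tau^2\max\{d(x,y),\tau^2\}^{\,n-1}} .
$$
The curvature is bounded, so $\det A_v(t)=t^{n-1}(1+O(t^2))$. In polar coordinates this gives
$$
\Bigl|H(x)-\int_M hK_x\,dy\Bigr|
\le\frac2\tau\int_{S_xM}\int_0^\tau\Bigl|1-\frac{\det A_v(t)}{\max\{t,\tau^2\}^{n-1}}\Bigr|\,dt\,dv\le C\tau .
$$
In the chart, let $G$ be the product of $K_x$ with the density of the Riemannian volume. Near the support of $f$ the function $G$ is Lipschitz with constant $C\tau^{-2n-1}$, and it vanishes outside a ball of radius $C\tau$. Moving the convolution from $f$ to $G$ we obtain
$$
\Bigl|\int_M hK_x\,dy\Bigr|=\Bigl|\int_{\R^n}f\cdot(G-G_\delta)\Bigr|\le C\,\delta\,\tau^{-2n-1}\,\tau^n=C\tau . \qedhere
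$$
\end{proof}

We now transfer this estimate from the curvature to $\psi$. The form of the result is that of Haj\l asz's pointwise inequality for Sobolev functions \cite{Ha96}.

\begin{proposition}\label{prop:holder}
Let $g$ be an Anosov metric of class $C^2$. There are $\alpha>0$ and Borel functions $e_r:SM\to[0,\infty)$, $r>0$, such that
\begin{enumerate}
\item $|\psi(v)-\psi(\tilde v)|\le e_r(v)+e_r(\tilde v)$ whenever $d(v,\tilde v)\le r$,
\item $\int e_r\,dm\le Cr^\alpha$,
\item the $e_r$ are uniformly bounded, and $\sup e_r\to0$ as $r\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\omega$ be the modulus of continuity of $\psi$. If $e_r$ satisfies (1) and (2), then $\min\{e_r,\omega(r)\}$ satisfies all three conditions. For $r$ bounded away from zero we may take $e_r=\omega(r)$. So it remains to achieve (1) and (2) for small $r$.

By a partition of unity, write the curvature tensor as a finite sum $\sum_i f_i\,\Xi_i$. Here the $\Xi_i$ are smooth covariant $4$-tensors on $M$ and the $f_i$ are continuous functions, each compactly supported in a chart. Along a geodesic $\gamma$ with parallel normal frame $E_1,\dots,E_{n-1}$ we then have
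$$
R(t)=\sum_i f_i(\gamma(t))\,\Xi_i(t),\qquad \Xi_i(t)=\bigl(\Xi_i(E_j,\gamma',\gamma',E_k)\bigr)_{j,k}.
$$
The matrices $\Xi_i(t)$ are $C^1$ functions of the frame. Parallel transport along geodesics is the flow of a $C^1$ vector field on the compact orthonormal frame bundle. So there is $\Lambda>0$ such that it expands distances at most by a factor $Ce^{\Lambda|t|}$. Put
$$
\delta=r^{1/4},\qquad \tau=\delta^{1/(n+2)},\qquad h_i=f_i-(f_i)_\delta,
$$
and let $L$ be the largest integer multiple of $\tau$ with $e^{\Lambda L}\le r^{-1/2}$.

Let $d(v,\tilde v)\le r$. Choose parallel frames along $\gamma=\gamma_v$ and $\tilde\gamma=\gamma_{\tilde v}$ which are $Cr$-close at time $0$. They are $Cr^{1/2}$-close on $[-L,0]$. Objects belonging to $\tilde v$ carry a tilde. The functions $(f_i)_\delta$ are Lipschitz with constant $C/\delta$, so on $[-L,0]$
\begin{equation}\label{eq:R}
R(t)-\tilde R(t)=\sum_i h_i(\gamma(t))\,\Xi_i(t)-\sum_i h_i(\tilde\gamma(t))\,\tilde\Xi_i(t)+O(r^{1/4}).
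\end{equation}
The matrix $W=(Y')^*\tilde Y-Y^*\tilde Y'=Y^*(U-\tilde U)\tilde Y$ satisfies $W'=-Y^*(R-\tilde R)\tilde Y$ and $\tr W(0)=\psi(v)-\psi(\tilde v)$. By \eqref{eq:Y}, the matrices $Y,\tilde Y,Y',\tilde Y'$ have norm at most $Ce^{at}$ for $t\le0$. In particular $\|W(-L)\|\le Cr^{a/\Lambda}$, and therefore
\begin{equation}\label{eq:W}
|\psi(v)-\psi(\tilde v)|\le Cr^{a/\Lambda}+C\Bigl\|\int_{-L}^0Y^*(R-\tilde R)\tilde Y\,dt\Bigr\| .
\end{equation}
Insert \eqref{eq:R}. The error term contributes at most $Cr^{1/4}$. The matrix $G_i=Y^*\Xi_i\tilde Y$ satisfies $\|G_i\|+\|G_i'\|\le Ce^{at}$ for $t\le0$. On each interval $[-j\tau,-(j-1)\tau]$ we replace $G_i$ by its value at one end point. Since $\sum_{j\ge1}\tau e^{-aj\tau}\le C$, this yields
$$
\Bigl\|\int_{-L}^0h_i(\gamma(t))\,G_i(t)\,dt\Bigr\|\le C\tau+C\sum_{j\ge1}\tau e^{-aj\tau}\,|I_\tau h_i(\phi^{-j\tau}v)| .
$$
The terms with $\tilde\gamma$ obey the same bound with $\tilde v$ in place of $v$. Hence, by \eqref{eq:W}, condition (1) holds for
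$$
e_r(v)=C\Bigl(r^{a/\Lambda}+r^{1/4}+\tau+\sum_i\sum_{j\ge1}\tau e^{-aj\tau}\,|I_\tau h_i(\phi^{-j\tau}v)|\Bigr).
$$
By Proposition \ref{prop:average} and the Cauchy--Schwarz inequality, $\int|I_\tau h_i|\,dm\le C\tau^{1/2}$. As $m$ is invariant, (2) follows with $\alpha=\min\{a/\Lambda,\,1/(8n+16)\}$.
\end{proof}

\begin{remark}
The argument does not apply to Finsler metrics. By \cite[Proposition 3.1]{KS22} these realize arbitrary $C^2$ small perturbations of the Hamiltonian. Their curvature is a tensor on $SM$ rather than on $M$, and its oscillations need not cancel along geodesics.
\end{remark}

\section{Broken geodesics and absolute continuity}\label{sec:broken}
In this section $g$ is an Anosov metric of class $C^2$. For a small $\theta>0$ let
$$
\mathcal D=\{(v,w)\mid v,w\in S_yM \text{ for some } y\in M,\ \angle(v,w)<\theta\},
$$
equipped with the finite measure $d\mu=dy\,dv\,dw$. The local product structure assigns to each $(v,w)\in\mathcal D$ a vector $[v,w]\in SM$ and a number $\beta=\beta(v,w)\in[-1,1]$. Both depend continuously on $(v,w)$, we have $\beta(v,v)=0$, and, after decreasing $a$ if necessary,
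\begin{equation}\label{eq:bracket}
\begin{aligned}
d(\phi^t[v,w],\phi^tv)&\le Ce^{at}&&\text{for } t\le0,\\
d(\phi^t[v,w],\phi^{t+\beta}w)&\le Ce^{-at}&&\text{for } t\ge-1 .
\end{aligned}
\end{equation}
If $v$ and $w$ are lifted to a common fibre of $SX$, these estimates hold in $SX$ for a suitable lift of $[v,w]$. Thus the geodesic of $[v,w]$ shadows the broken geodesic which arrives along $v$ and leaves along $w$. Geodesics in $X$ are minimizing, so \eqref{eq:bracket} and the triangle inequality give
\begin{equation}\label{eq:beta}
\beta(v,w)=\lim_{T\to\infty}\bigl(2T-d(\gamma_v(-T),\gamma_w(T))\bigr)\ge 2-d(\gamma_v(-1),\gamma_w(1))>0
\end{equation}
whenever $v\ne w$.

Our goal is to show that $[v,w]$ is typical for $m$ if $(v,w)$ is typical for $\mu$. Let $C_1$ be the constant in \eqref{eq:close} below, which depends only on $g$. For $k\in\Z$ put $r_k=C_1e^{a}e^{-a|k|}$ and
$$
S_k(v)=\int_{k-1}^{k+2}e_{r_k}(\phi^tv)\,dt,\qquad S(v)=\sum_{k\in\Z}S_k(v).
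$$
The function $S$ replaces the uniform distortion bound of the smooth theory.

\begin{proposition}\label{prop:moment}
For every $\lambda>0$ we have $\int e^{\lambda S}\,dm<\infty$.
\end{proposition}
\begin{proof}
Put $c=a\alpha/2$. By Proposition \ref{prop:holder} we have $\int S_k\,dm\le Ce^{-2c|k|}$, and the numbers $\varepsilon_k=\sup S_k$ are finite and tend to zero as $|k|\to\infty$. Markov's inequality gives $m\{S_k>e^{-c|k|}\}\le Ce^{-c|k|}$. Let $N(v)$ be the supremum of all $|k|$ with $S_k(v)>e^{-c|k|}$, and $N(v)=0$ if there is no such $k$. Then $m\{N\ge j\}\le Ce^{-cj}$ and
$$
S(v)\le C+\sum_{|k|\le N(v)}\varepsilon_k .
$$
Since $\varepsilon_k\to0$, there is a constant $C_\lambda$ with $\lambda S\le C_\lambda+cN/2$. This proves the claim.
\end{proof}

\begin{remark}
Here the continuity of the curvature, and not only its boundedness, is essential. It enters through $\varepsilon_k\to0$. Without it the proof would only give the moments with small $\lambda$, while we need $\lambda=2$.
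\end{remark}

\begin{theorem}\label{thm:ac}
For every Borel set $Z\subset SM$ we have
$$
(\mu\otimes dq)\{(v,w,q)\in\mathcal D\times[0,1]\mid \phi^{-q}[v,w]\in Z\}\le C\,m(Z)^{1/4}.
$$
In particular, if $m(Z)=0$, then $\phi^s[v,w]\notin Z$ for almost all $(v,w,s)\in\mathcal D\times\R$.
\end{theorem}
\begin{proof}
Let $T$ be a large integer. No constant below depends on $T$. Equip $\mathcal D\times[0,1]^2$ with the measure $P=\mu\otimes dq\otimes dq'$. Given $(v,w,q,q')$, lift $v,w$ to a common fibre $S_yX$ and put
$$
x=\gamma_v(-T-q),\qquad z=\gamma_w(T+q').
$$
Since $\exp_y$ is a diffeomorphism, this identifies $\mathcal D\times[0,1]^2$ with a set $\mathcal T$ of triples $(x,y,z)$ in $X^3/\Gamma$. Using polar coordinates about $y$ and the symmetry of $\Theta$, we see that on $\mathcal T$
$$
dP=\frac{dx\,dy\,dz}{\Theta(x,y)\,\Theta(y,z)} .
$$
We compare $P$ with the measure
$$
dQ=\frac{dx\,dy\,dz}{\Theta(x,z)}
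$$
on the same set $\mathcal T$. Let $\eta$ be the unit tangent vector of the geodesic from $x$ to $z$ at distance $T$ from $x$. It depends only on $(x,z)$.

We first locate $\eta$. Put $u=[v,w]$. By \eqref{eq:bracket}, the points $x$ and $z$ lie within $Ce^{-aT}$ of $\gamma_u(-T-q)$ and $\gamma_u(T+q'-\beta)$, respectively. Hence $|d(x,z)-2T|\le3$, and Proposition \ref{prop:theta}(2) gives
\begin{equation}\label{eq:eta}
d(\phi^t\eta,\phi^{t-q}u)\le Ce^{-aT}\qquad\text{for } |t|\le T .
\end{equation}
Together with \eqref{eq:bracket} this yields a constant $C_1$ such that
\begin{equation}\label{eq:close}
\begin{aligned}
d(\phi^t\eta,\phi^{t-q}v)&\le C_1e^{-a|t|}&&\text{for } -T\le t\le0,\\
d(\phi^t\eta,\phi^{t-q+\beta}w)&\le C_1e^{-a|t|}&&\text{for } 0\le t\le T .
\end{aligned}
\end{equation}

Next we show that $\eta$ is typical under $Q$. Polar coordinates about $x$ and the invariance of $m$ show that the map $(x,z)\mapsto(\eta,d(x,z))$ sends the measure $dx\,dz/\Theta(x,z)$ on $X^2/\Gamma$ to $m\otimes d\ell$. On $\mathcal T$, the distance $d(x,z)$ lies in an interval of length $6$, and by \eqref{eq:close} the point $y$ lies in a ball of bounded radius about $\pi\eta$. Integrating first over $y$, we obtain for every Borel function $G\ge0$ on $SM$
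\begin{equation}\label{eq:Q}
\int_{\mathcal T}G(\eta)\,dQ\le C\int G\,dm .
\end{equation}
On the other hand, the definition of $P$ gives
\begin{equation}\label{eq:P}
\int_{\mathcal T}G(v)\,dP=\int_{\mathcal T}G(w)\,dP\le C\int G\,dm .
\end{equation}

Now we estimate the density $\rho=dP/dQ=\Theta(x,z)/\bigl(\Theta(x,y)\Theta(y,z)\bigr)$. By Proposition \ref{prop:theta}(1) and the boundedness of $\psi$,
$$
\log\rho\le C+\int_{-T}^0|\psi(\phi^t\eta)-\psi(\phi^{t-q}v)|\,dt+\int_0^T|\psi(\phi^t\eta)-\psi(\phi^{t-q+\beta}w)|\,dt .
$$
For $t\in[k,k+1]$ the distances in \eqref{eq:close} are at most $r_k$, and the times $t$, $t-q$, $t-q+\beta$ lie in $[k-1,k+2]$. So Proposition \ref{prop:holder}(1) gives
$$
\rho\le Ce^{S(\eta)+S(v)+S(w)} .
$$
We write $dP=\rho^{1/2}\rho^{1/2}dQ$, apply this bound to one factor, and use the Cauchy--Schwarz inequality:
\begin{align*}
P\{\eta\in Z\}&\le C\int_{\mathcal T}\mathbf 1_Z(\eta)\,e^{S(\eta)/2}\cdot e^{(S(v)+S(w))/2}\rho^{1/2}\,dQ\\
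&\le C\Bigl(\int_{\mathcal T}\mathbf 1_Z(\eta)\,e^{S(\eta)}\,dQ\Bigr)^{1/2}\Bigl(\int_{\mathcal T}e^{S(v)+S(w)}\,dP\Bigr)^{1/2}.
\end{align*}
By \eqref{eq:Q}, the first integral is at most $Cm(Z)^{1/2}\bigl(\int e^{2S}dm\bigr)^{1/2}$. By \eqref{eq:P}, the second is at most $C\int e^{2S}dm$. Proposition \ref{prop:moment} therefore gives
$$
P\{\eta\in Z\}\le C\,m(Z)^{1/4}.
$$

Finally let $T\to\infty$. The measure $P$ on $\mathcal D\times[0,1]^2$ does not depend on $T$, and $\eta$ converges to $\phi^{-q}[v,w]$ by \eqref{eq:eta}. Fatou's lemma proves the asserted inequality for open sets $Z$. It extends to Borel sets by the outer regularity of $m$. For the last assertion, apply it to the null sets $\phi^jZ$, $j\in\Z$.
\end{proof}

\section{Ergodicity and characterization of stably ergodic metrics}\label{sec:ergodic}
We are now ready to derive the two theorems of the introduction. Call $v,v'\in SM$ asymptotic if $d(\phi^tv,\phi^tv')$ tends to zero exponentially fast, either as $t\to+\infty$ or as $t\to-\infty$. The next statement is a version of Hopf's argument. The use of $\beta$ to produce periods along the flow follows Babillot \cite{Ba02}.

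\begin{proposition}\label{prop:hopf}
Let $g$ be an Anosov metric of class $C^2$ and let $F$ be a bounded Borel function on $SM$. Suppose there is a set $\Omega$ of full measure such that $F(v)=F(v')$ for all asymptotic $v,v'\in\Omega$. Then $F$ is constant almost everywhere.
\end{proposition}
\begin{proof}
Put $F_v(s)=F(\phi^sv)$. For almost all $(v,w,s)\in\mathcal D\times\R$, the vectors $\phi^sv$ and $\phi^{s+\beta(v,w)}w$ lie in $\Omega$ by Fubini's theorem, and $\phi^s[v,w]$ lies in $\Omega$ by Theorem \ref{thm:ac}. By \eqref{eq:bracket} the third vector is asymptotic to each of the first two. Hence for $\mu$-almost all $(v,w)$
\begin{equation}\label{eq:shift}
F_v=F_w(\,\cdot+\beta(v,w))\quad\text{in } L^\infty(\R).
\end{equation}
The measure $\mu$ is symmetric, so we may also exchange $v$ and $w$. It follows that $\beta(v,w)+\beta(w,v)$ is a period of $F_v$ for almost all $(v,w)$. By \eqref{eq:beta} this number is positive for $w\neq v$, and it tends to zero as $w\to v$. So for almost all $v$ the function $F_v$ has arbitrarily small periods and is constant in $L^\infty(\R)$. Thus $F$ is flow invariant modulo null sets.

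Now \eqref{eq:shift} says that $F(v)=F(w)$ for $\mu$-almost all $(v,w)$. The fibres of $SM$ are connected, so $F=F_0\circ\pi$ almost everywhere for some function $F_0$ on $M$. By invariance, $F_0(x)=F_0(\gamma_v(t))$ for almost all $(x,v,t)$. In polar coordinates this means that $F_0(x)=F_0(x')$ for almost all pairs of nearby points. Since $M$ is connected, $F_0$ is constant almost everywhere.
\end{proof}

For a finite partition $\mathcal P$ of $SM$, let $\mathcal A^\pm(\mathcal P)$ be the intersection over $N$ of the $\sigma$-algebras generated by the partitions $\phi^{\mp k}\mathcal P$, $k\ge N$. We use two facts from the theory of Rokhlin and Sinai \cite{Ro67}. The $\sigma$-algebras $\mathcal A^+(\mathcal P)$ and $\mathcal A^-(\mathcal P)$ agree modulo null sets. Moreover, $\phi^1$ is a Kolmogorov automorphism if they are trivial for an increasing sequence of finite partitions which generates the Borel $\sigma$-algebra.

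\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
Let $\mathcal P$ be the partition given by a $C^1$ triangulation of $SM$, and let $\partial\mathcal P$ be the skeleton of codimension one. The $r$-neighborhood of $\partial\mathcal P$ has measure $O(r)$. By the Borel--Cantelli lemma, the set $\Omega_0$ of all $v$ with $d(\phi^kv,\partial\mathcal P)>k^{-2}$ for all but finitely many $k\in\Z$ has full measure. Suppose $v,v'\in\Omega_0$ are asymptotic as $t\to+\infty$. Then $\phi^kv$ and $\phi^kv'$ lie in the same element of $\mathcal P$ for all large $k$, so no set in $\mathcal A^+(\mathcal P)$ separates $v$ from $v'$. The same holds for $t\to-\infty$ and $\mathcal A^-(\mathcal P)$.

Let $Z^+\in\mathcal A^+(\mathcal P)$ and choose $Z^-\in\mathcal A^-(\mathcal P)$ equal to it modulo a null set. Proposition \ref{prop:hopf} applies to $F=\mathbf 1_{Z^+}$ and $\Omega=\Omega_0\setminus(Z^+\triangle Z^-)$. Hence $Z^+$ has zero or full measure. Applying this to the iterated barycentric subdivisions of a fixed triangulation, we conclude that $\phi^1$ is a Kolmogorov automorphism. In particular $\phi^1$ is mixing. For $f\in L^2(m)$ the set $\{f\circ\phi^s\mid 0\le s\le1\}$ is compact in $L^2(m)$, so the flow is mixing as well, and hence ergodic.
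\end{proof}

For Theorem \ref{thm:stable} we need to extend to $C^2$ metrics Ruggiero's theorem \cite{Ru91} on the interior of the set of metrics without conjugate points. The perturbation is of the same kind as his. We only have to keep track of its size in a form that passes to the limit.

\begin{theorem}\label{thm:ruggiero}
Let $g$ be a metric of class $C^2$ on $M$. If no smooth metric in some $C^2$ neighborhood $\mathcal U$ of $g$ has conjugate points, then $g$ is Anosov.
\end{theorem}
\begin{proof}
We claim that for sufficiently small $\varepsilon>0$
\begin{equation}\label{eq:index}
\int\bigl(|h'|^2-\langle R(t)h,h\rangle\bigr)\,dt\ge\varepsilon\int|h|^2\,dt
\end{equation}
along every geodesic of $g$ and for every $C^1$ map $h:\R\to\R^{n-1}$ with compact support. Suppose \eqref{eq:index} fails for some geodesic and some $h$ supported in $[-N,N]$. Then it also fails for a unit speed geodesic $\gamma$ of a smooth metric $g_1$, which may be taken as $C^2$ close to $g$ as we like.

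The image $\gamma([-N,N])$ is an immersed arc or closed curve with finitely many self-intersections. Choose a smooth function $\chi$ on this curve with values in $[0,1]$. We require that it vanishes near the self-intersections and end points and equals $1$ outside a set of very small length. Let $(t,\xi)$ be Fermi coordinates of $g_1$ along the support of $\chi$. Fix a radial function $\Phi$ on $\R^{n-1}$, smooth and with compact support, such that $\Phi(\xi)=|\xi|^2$ near $0$. For small $\kappa>0$ put
$$
f(t,\xi)=-\tfrac{\varepsilon}{2}\,\chi(t)\,\kappa^2\,\Phi(\xi/\kappa).
$$
All derivatives of $f$ of order at most two are $O(\kappa)$, except for the second derivatives in $\xi$, which are bounded by a universal multiple of $\varepsilon$. Hence the $C^2$ norm of $f$ in a fixed finite atlas is at most $C\varepsilon+O(\kappa)$. Here $C$ is uniform for $g_1$ near $g$, while the term $O(\kappa)$ may depend on $g_1$ and $\chi$. If $\varepsilon$ was chosen small in terms of $g$ and $\mathcal U$, then $e^{2f}g_1\in\mathcal U$ for small $\kappa$.

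Both $f$ and $df$ vanish along the curve. So $\gamma|_{[-N,N]}$ is a unit speed geodesic of $e^{2f}g_1$ with the same parallel frames, and its curvature matrix is changed by $+\varepsilon\chi\,\id$. If the set where $\chi\ne1$ is short enough, the index form of $e^{2f}g_1$ is negative on $h$. Then $e^{2f}g_1$ has conjugate points. This contradiction proves \eqref{eq:index}.

Let $J$ be a bounded normal Jacobi field of $g$ on $\R$. Let $\zeta$ be a cutoff function which equals $1$ on $[-N,N]$, is supported in $[-2N,2N]$ and satisfies $|\zeta'|\le2/N$. Applying \eqref{eq:index} to $h=\zeta J$ and integrating by parts, we get
$$
\varepsilon\int_{-N}^N|J|^2\,dt\le\int(\zeta')^2|J|^2\,dt\le\frac{8}{N}\sup|J|^2 .
$$
Letting $N\to\infty$ gives $J=0$. So the restriction of $D\phi^t$ to the bundle of normal Jacobi fields has no nonzero bounded orbit. The geodesic flow is chain recurrent, because it preserves a finite measure of full support. By Selgrade's theorem \cite{Se75}, a continuous linear flow over a compact chain recurrent base is hyperbolic if it has no nonzero bounded orbit. Hence $g$ is Anosov.
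\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The Anosov metrics form an open subset of $\mathcal R^2(M)$. By Theorem \ref{thm:ergodic} their geodesic flows are ergodic, and so topologically transitive.

Conversely, let $\mathcal U\subset\mathcal R^2(M)$ be an open set of metrics with topologically transitive geodesic flows. This includes the case that they are ergodic. By \cite[Theorem 2]{KS22}, a smooth metric on a closed surface is Anosov if all $C^2$ close smooth metrics have topologically transitive geodesic flows. Thus every smooth metric in $\mathcal U$ is Anosov, and by Theorem \ref{thm:KE} it has no conjugate points. Theorem \ref{thm:ruggiero} shows that every metric in $\mathcal U$ is Anosov.
\end{proof}

\begin{remark}
Only the appeal to \cite{KS22} requires $M$ to be a surface. In higher dimensions there are open sets of smooth metrics with conjugate points whose geodesic flows are topologically transitive, by recent work of de Jesus, Pi\~neyr\'ua and Roma\~na \cite{JPR26}.
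\end{remark}

\end{document}
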